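\documentclass[12pt,letterpaper]{amsart}
\usepackage{amssymb,amsthm}

\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\numberwithin{theorem}{section}

\title[GWP for the radial 2d Zakharov system]{Global well-posedness and mass concentration for the radial 2d Zakharov system with $L^2$ Schr\"odinger data}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The 2d Zakharov system is locally well-posed for $(u,n,\partial_tn)\in L^2\times H^{-1/2}\times H^{-3/2}$. We show that radial solutions in this space are global if the mass of $u$ is below the mass of the ground state. This threshold cannot be raised. For arbitrary mass, we show that a radial solution which blows up concentrates at least the ground state mass at the origin. Following Colliander, Holmer and Tzirakis, we use mass conservation to restart the estimates for $u$ and then add up the increments of $n$. The increments produced by low temporal frequencies of $u$ are cancelled by a spectrally truncated Hamiltonian.
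\end{abstract}

\maketitle

\section{Introduction}

In the plane, the Zakharov system with prescribed initial data reads
\begin{equation}
\label{E:Z}
\left\{
\begin{aligned}
&i\partial_tu+\Delta u=nu && x\in\R^2,\ t\in\R\\
&\partial_t^2n-\Delta n=\Delta|u|^2\\
&(u,n,\partial_tn)|_{t=0}=(u_0,n_0,n_1).
\end{aligned}
\right.
\end{equation}
The envelope $u$ of the electric field is complex and the ion density fluctuation $n$ is real. The mass $\|u(t)\|_{L^2}^2$ is conserved. If $\partial_tn=-\dv v$ for a gradient field $v\in L^2$, then regular solutions also conserve the Hamiltonian
\begin{equation}
\label{E:Ham}
\int\left(|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|v|^2\right)dx .
\end{equation}
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$. Weinstein's inequality \cite{Wei83}
\begin{equation}
\label{E:GN}
\|g\|_{L^4}^4\le 2\|Q\|_{L^2}^{-2}\|g\|_{L^2}^2\|\nabla g\|_{L^2}^2
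\end{equation}
makes \eqref{E:Ham} coercive when $\|u_0\|_{L^2}<\|Q\|_{L^2}$.

Bejenaru, Herr, Holmer and Tataru \cite{BHHT09} proved local well-posedness (\textsc{LWP}) of \eqref{E:Z} in
$$\mathbf H=L^2\times H^{-1/2}\times H^{-3/2},$$
and showed that the flow map fails to be $C^2$ in rougher Sobolev spaces. In dimension one, global well-posedness (\textsc{GWP}) at this regularity is a theorem of Colliander, Holmer and Tzirakis \cite{CHT08}. In dimension two the global theory has needed much more regularity. For $\|u_0\|_{L^2}\le\|Q\|_{L^2}$, \textsc{GWP} in $H^1\times L^2\times H^{-1}$ follows from the work of Glangetas and Merle \cite{GM94b} and of Bourgain and Colliander \cite{BC96}. Below the ground state mass, and for wave data of finite energy, the $I$-method \cite{CKSTT02} gives \textsc{GWP} for $u_0\in H^s$ with $s>\frac34$ (Fang, Pecher and Zhong \cite{FPZ09}), $s>\frac23$ (Pecher \cite{Pec12}) and $s>\frac9{14}$ (Kishimoto \cite{Kis13}). The last two papers also allow some negative regularity for $n$, at the price of a larger $s$. Kishimoto reaches approximately $H^{0.699}\times H^{-0.301}$. For recent work on the torus, see \cite{Wan26}. We prove that for radial data no regularity beyond $\mathbf H$ is needed.

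\begin{theorem}
\label{T:global}
The system \eqref{E:Z} is globally well-posed for radial $(u_0,n_0,n_1)\in L^2\times H^{-1/2}\times H^{-3/2}$ with $\|u_0\|_{L^2}<\|Q\|_{L^2}$. That is, the local solution extends to $(u,n,\partial_tn)\in C(\R;\mathbf H)$, and on each bounded time interval it is a locally Lipschitz function of the data.
\end{theorem}

\begin{remark}
The threshold is sharp, since Glangetas and Merle \cite{GM94a} constructed radial blow-up solutions with mass arbitrarily close to that of $Q$. The subsonic limit of \eqref{E:Z} is the focusing cubic Schr\"odinger equation. For that equation, \textsc{GWP} in $L^2$ below the same threshold is due to Killip, Tao and Visan \cite{KTV09} for radial data and to Dodson \cite{Dod15} in general. We do not use these results.
\end{remark}

Theorem \ref{T:global} is a consequence of a statement about solutions of any mass. Write $\|n(t)\|_{\mathcal W}=\|n(t)\|_{H^{-1/2}}+\|\partial_tn(t)\|_{H^{-3/2}}$.

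\begin{theorem}
\label{T:conc}
Let $(u,n)$ be a radial solution of \eqref{E:Z} with data in $\mathbf H$ and finite maximal existence time $T^*>0$. If $R(t)>0$ and $R(t)\|n(t)\|_{\mathcal W}\to\infty$ as $t\uparrow T^*$, then
$$\limsup_{t\uparrow T^*}\int_{|x|\le R(t)}|u(t,x)|^2\,dx\ \ge\ \|Q\|_{L^2}^2 .$$
\end{theorem}

The lifespan bound in \cite{BHHT09} gives $\|n(t)\|_{\mathcal W}\gtrsim(T^*-t)^{-1/2}$ near $T^*$. So any $R(t)$ with $R(t)(T^*-t)^{-1/2}\to\infty$ is allowed. Concentration of the ground state mass was proved in \cite{GM94b} for $u_0\in H^1$, and by Fang and Zhong \cite{FZ09,ZF09} for $u_0\in H^s$, $s>\frac{12}{13}$, in both cases with $n_0\in L^2$.

\begin{remark}
We do not treat nonradial data or the case $\|u_0\|_{L^2}=\|Q\|_{L^2}$, and we obtain no rate for the growth of $\|n(t)\|_{\mathcal W}$. Symmetry is essential in Section \ref{S:smoothing}. Without it, a potential that is small in $L^2(\R^2)$ can trap waves of positive energy \cite{IJ03}.
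\end{remark}

\subsection{Outline of method}

The scheme of \cite{CHT08} rests on the fact that $\|u\|_{L^2}$ is conserved however large $n$ is. A short-time estimate for $u$ can therefore be restarted any number of times with the same constant. The norm of $n$ changes by a small increment at each step. If the steps needed to double that norm fill a time interval whose length is independent of the size of $n$, the solution is global.

In the plane this count was carried out in \cite{BHHT09}. It gives an interval of length $\|n\|_{\mathcal W}^{-2}$, which is optimal for large mass. A global argument must therefore also use the sign information in \eqref{E:Ham}, although \eqref{E:Ham} is infinite for our data.

Fix a large frequency $\Lambda$ and put $\omega=\Lambda^2$. We follow the quantity
$$E_\Lambda=\big\la F(-\Delta+n)u,u\big\ra+\tfrac12\|I(n,v)\|_{L^2}^2 .$$
Here $F$ is the identity function cut off at $|E|\sim\omega$, and $I$ has symbol $\sim\min(1,\omega/|\xi|)^{1/2}$. Thus both components are truncated at the same \emph{temporal} frequency $\omega$. For any data in $\mathbf H$ we have $E_\Lambda(0)=o(\omega)$ as $\Lambda\to\infty$. We show that, as long as $\|I(n,v)\|_{L^2}^2\le\delta\omega$,
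\begin{equation}
\label{E:outline}
|E_\Lambda(T)-E_\Lambda(0)|\lesssim\omega\,(T^{1/4}+\Lambda^{-1/10}).
\end{equation}
Below the ground state mass, this advances the solution by a time that depends only on the mass.

The condition $E_\Lambda(0)=o(\omega)$ comes with no rate. So we cannot expand in powers of $n$, and we decompose $u$ by temporal frequency instead. The low temporal frequencies cancel in $E_\Lambda$, up to terms of size $T^{1/4}\omega$. The high ones are handled by counting steps.

At temporal frequency $\sim\omega$, each time interval on which $u$ disperses like a free wave contributes about $\Lambda$ to the increment. We can thus afford $o(\Lambda)$ intervals per unit time, while the usual local theory needs $\Lambda^2$. A radial Morawetz estimate lowers the effective number to $\Lambda^{1+}$, which just fails. That estimate also shows, however, that the energy density of $n$ is approximately transported at unit speed. Using this density as a weight lowers the number to $\Lambda^{2/3+}$.

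Several devices come from elsewhere. The operator $I$ is that of \cite{CKSTT02}. The divided difference of $F$ in Section \ref{S:Zak} is the analogue, for $-\Delta+n$, of the multiplier in the modified energy of \cite{FPZ09}. Temporal frequency weights were used for the Zakharov system in \cite{CHN23}. Morawetz multipliers adapted to a radial weight appear in \cite{BRV97}. Weights built from a transported density are in the spirit of Alinhac's ghost weight \cite{Ali01} and of the interaction functionals in \cite{PV09}. The passage from an energy inequality to concentration follows \cite{MT90,GM94b}.

\section{Basic estimates for the potential and commutator terms}
\label{S:basic}

We use the following form of \cite[Theorem 1.1]{BHHT09}. Data in $\mathbf H$ launch a solution in $C([0,T];\mathbf H)$, unique in a Bourgain space, with $T$ bounded below in terms of the norm of the data. The solution map is locally Lipschitz. It is constructed by a contraction argument for an equation with bounded linear and bilinear terms, so it is in fact smooth. It commutes with rotations, so radial symmetry is preserved. It also commutes with translations. Differentiating in the translation parameter shows that $H^\infty$ data give $H^\infty$ solutions on the whole interval of existence. By approximation, mass is conserved. If $T^*<\infty$, then $\|n(t)\|_{\mathcal W}\to\infty$ as $t\uparrow T^*$.

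Fix an even $\chi\in C_0^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$. The letters $k,K,\Lambda$ denote dyadic integers. We use the spatial and temporal projections
$$P_{\le k}=\chi(|\nabla|/k),\qquad \Pi_{\le K}=\chi(i\partial_t/K^2).$$
Put $P_k=P_{\le k}-P_{\le k/2}$, with $P_1=P_{\le1}$, and $\Pi_K=\Pi_{\le K}-\Pi_{\le K/2}$. The operator $\Pi_K$ localizes the modulus of the temporal frequency to $[K^2/4,2K^2]$. We write $n_{\le k}=P_{\le k}n$ and $\rho=|u|^2$.

As in \cite{GM94b}, we separate the low frequencies of $n_1$. Let $n_{1L}=P_{\le1}n_1$ and
$$v(t)=-\nabla\Delta^{-1}(n_1-n_{1L})-\int_0^t\nabla(n+\rho)\,dt',\qquad U=(n,v).$$
Then
\begin{equation}
\label{E:first}
\partial_tn+\dv v=n_{1L},\qquad \partial_tv+\nabla n=-\nabla\rho .
\end{equation}
The pair $U$ lies in $C_tH^{-1/2}$ and depends continuously on the solution. At low frequencies this follows from the formula for $v$. At high frequencies it follows from \eqref{E:first}, since $v$ is a gradient.

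Let $\omega=\Lambda^2$. Let $I$ have symbol $m_I(|\xi|/\omega)$, where $0<m_I\le1$ is smooth, $m_I(s)=1$ for $s\le1$, and $m_I(s)=s^{-1/2}$ for $s\ge2$. Set
$$\beta_k=\max(\Lambda,k^{1/2}),\qquad \kappa=10^{-3}.$$

Except in the proofs of the two theorems, $(u,n)$ will be a radial $H^\infty$ solution on $[0,T]$, with $0<T\le1$, satisfying
\begin{equation}
\label{E:standing}
\|u_0\|_{L^2}\le M,\qquad \sup_{0\le t\le T}\|IU(t)\|_{L^2}^2\le\delta\omega,\qquad \|n_{1L}\|_{L^2}\le\Lambda^{1/2}.
\end{equation}
Here $\delta$ is a small absolute constant, fixed in Lemmas \ref{L:elliptic} and \ref{L:smoothing}, and $\Lambda\ge\delta^{-1}$ is sufficiently large. Implicit constants may depend on $M$ and $\delta$, but not on $\Lambda$, $T$ or higher norms of the solution. A constant in front of an explicit power of $\delta$ is absolute.

Extend $U$ to all times by $U(t)=U(0)$ for $t<0$ and $U(t)=U(T)$ for $t>T$. Extend $u$ by solving $i\partial_tu+\Delta u=nu$. Then $\|u(t)\|_{L^2}\le M$ for all $t$. Since $-\Delta+n$ is constant outside $[0,T]$, we also have $u,\partial_tu\in L^\infty(\R;H^m)$ for every $m$. This qualitative bound justifies all the decompositions below.

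Our space-time norms are \emph{uniformly local in time}:
$$\|g\|_{L^pL^q}=\sup_{t_0\in\R}\|g\|_{L^p([t_0,t_0+1];L^q(\R^2))}.$$
They are translation invariant, so convolutions with integrable kernels are bounded on them. By \eqref{E:first} and \eqref{E:standing},
\begin{equation}
\label{E:nbounds}
\|P_{\le k}U\|_{L^\infty L^2}\lesssim\delta^{1/2}\beta_k,\qquad \|\partial_tn_{\le k}\|_{L^\infty L^2}\lesssim\delta^{1/2}k\beta_k .
\end{equation}

Call a positive weight \emph{slowly varying at frequency $k$} if its values at any two points $x,y$ differ by a factor $O(\la k(x-y)\ra^{12})$. Convolution with a Schwartz kernel at scale $k^{-1}$ or finer is bounded on the corresponding weighted $L^p$ spaces. Bernstein's inequalities at frequencies $\gtrsim k$ also hold there. For real $k\ge1$ put
$$r_k(x)=(|x|^2+k^{-2})^{1/2},\qquad \Gamma_k(x)=c\,k^2\la kx\ra^{-10},\qquad \int\Gamma_k=1 .$$

\begin{lemma}[Radial estimates]
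\label{L:radial}
Let $\mathcal T$ be convolution with a kernel of size $O(\Gamma_k)$, and let $g$ be radial. Then
\begin{align*}
\|r_k\mathcal Tg\|_{L^\infty}&\lesssim k\|g\|_{L^1},&
\|\mathcal Tg\|_{L^\infty}&\lesssim k\|r_k^{-1}g\|_{L^1},\\
\|r_k^{1/2}\mathcal Tg\|_{L^2}&\lesssim k^{1/2}\|g\|_{L^1},&
\|\mathcal Tg\|_{L^2}&\lesssim k^{1/2}\|r_k^{-1/2}g\|_{L^1}.
\end{align*}
\end{lemma}

\begin{proof}
The function $\Gamma_k*|g|$ is radial, so it equals its average over the circle of radius $|x|$. The arc length integral of $\Gamma_k$ over any circle is $O(k)$, and $\Gamma_k\lesssim k^2$. This proves the first estimate. The third follows from the first and $\|\mathcal Tg\|_{L^1}\lesssim\|g\|_{L^1}$. For the other two, move the weight across the kernel. This costs a factor $\la k(x-y)\ra$, which does not affect the argument.
\end{proof}

Let $\Pi$ be $\Pi_{\le K}$ or $\Pi_K$, and let $\frac1q=\frac12+\frac1p$. Then
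\begin{align}
\label{E:comm}
\big\|[\Pi,n_{\le8k}]g\big\|_{L^\infty L^q}&\lesssim\delta^{1/2}\frac{k\beta_k}{K^2}\|g\|_{L^\infty L^p},\\
\label{E:fast}
\big\|\Pi\big(n_{\le8k}(1-\Pi_{\le4K})g\big)\big\|_{L^\infty L^q}&\lesssim\delta^{1/2}\sum_{K'\ge8K}\frac{k\beta_k}{K'^2}\|\Pi_{K'}g\|_{L^\infty L^p}.
\end{align}
The first estimate is the mean value theorem and \eqref{E:nbounds}. For the second, in $\Pi(n_{\le8k}\Pi_{K'}g)$ we may replace $n_{\le8k}$ by $(1-\Pi_{\le K'/8})n_{\le8k}$. By \eqref{E:nbounds}, this has $L^\infty L^2$ norm $O(\delta^{1/2}k\beta_kK'^{-2})$.

\begin{lemma}[Elliptic estimates]
\label{L:elliptic}
For $K,k\ge\Lambda$,
\begin{align}
\label{E:ell1}
\|\Pi_{\le K}P_ku\|_{L^\infty L^2}&\lesssim(K+\beta_k)^2k^{-2},\\
\label{E:ell2}
\|\Pi_{\le K}P_{\le k}u\|_{L^\infty L^\infty}&\lesssim K+\log k,\\
\label{E:ell3}
\|\Pi_{\le K}(n_{\le8k}P_ku)\|_{L^\infty L^1}&\lesssim\beta_k(K+\beta_k)^2k^{-2}+\beta_kk^{-1}\log k .
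\end{align}
\end{lemma}

\begin{proof}
Let $Z\ge M$ be the least number for which \eqref{E:ell1} holds with constant $Z$. It is finite because $u$ is smooth. Use Bernstein's inequality, with the mass bound at frequencies $\le K$ and \eqref{E:ell1} above. Since $(K+\beta_{k'})^2\lesssim K^2+k'$, we obtain \eqref{E:ell2} with constant $CZ$.

In \eqref{E:ell1} and \eqref{E:ell3} we may assume $K\ge\beta_k$. Otherwise we write $\Pi_{\le K}=\Pi_{\le K}\Pi_{\le K_1}$ with $2\beta_k\le K_1\le4\beta_k$. Split $u=\Pi_{\le4K}u+(1-\Pi_{\le4K})u$ and use \eqref{E:nbounds} and \eqref{E:fast}. The left side of \eqref{E:ell3} is then at most
$$C\delta^{1/2}Z\Big(\frac{\beta_kK^2}{k^2}+\sum_{K'\ge8K}\frac{k\beta_k}{K'^2}\min\Big(1,\frac{K'^2}{k^2}\Big)\Big).$$
So \eqref{E:ell3} holds with constant $C\delta^{1/2}Z$.

It remains to bound $Z$. By the mass bound we need only consider $\beta_k\le K\le k$, and then $k\le K^2$. The equation for $u$ gives
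$$k^2\|\Pi_{\le K}P_ku\|_{L^\infty L^2}\le CK^2M+C\|\Pi_{\le K}P_k(nu)\|_{L^\infty L^2}.$$
We decompose
$$P_k(nu)=P_k(n_{\le8k}P_{\le k}u)+\sum_{k'>k}P_k(n_{\le8k'}P_{k'}u).$$
By \eqref{E:nbounds}, \eqref{E:fast} and \eqref{E:ell2}, the first term contributes
$$C\delta^{1/2}Z\beta_k(K+k/K)\le C\delta^{1/2}ZK^2.$$
For the sum, use Bernstein's inequality, \eqref{E:ell3}, and $\beta_{k'}\le\beta_k(k'/k)^{1/2}$. It contributes
$$C\delta^{1/2}Z(\beta_kK^2/k+\beta_k\log k)\le C\delta^{1/2}ZK^2.$$
Hence $Z\le CM+C\delta^{1/2}Z$, and $Z\le CM$ if $\delta$ is small.
\end{proof}

\begin{lemma}[Commutator estimates]
\label{L:G}
Let $K>\Lambda$, $L=K^2$, $\phi=\Pi_KP_{\le L}u$ and $V=n_{\le8L}$. Then
\begin{equation}
\label{E:phi}
(i\partial_t+\Delta)\phi=P_{\le L}(V\phi+G),\qquad \|V\|_{L^\infty L^2}\lesssim\delta^{1/2}K,
\end{equation}
where, for $K\le k\le L$,
$$\|P_{\le k}G\|_{L^\infty L^1}\lesssim\frac{k\beta_k}{K^2}+\frac{\beta_k}{k}\log K,\qquad
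\|P_{\le k}G\|_{L^\infty L^2}\lesssim\frac{k\beta_k}{K}+\beta_k\log K .$$
\end{lemma}

\begin{proof}
Take $G=[\Pi_K,V]P_{\le L}u+\sum_{k'>L}\Pi_K(n_{\le8k'}P_{k'}u)$. Then $P_{\le k}G=P_{\le k}(G_1+G_2)$, where $G_1=[\Pi_K,n_{\le8k}]P_{\le k}u$ and
$$G_2=\sum_{k<k'\le L}[\Pi_K,n_{\le8k'}]P_{k'}u+\sum_{k'>L}\Pi_K(n_{\le8k'}P_{k'}u).$$
By \eqref{E:comm}, $\|G_1\|_{L^\infty L^1}\lesssim k\beta_kK^{-2}$. In the remaining commutator estimates, apply \eqref{E:comm} to $\Pi_{\le4K}u$ and \eqref{E:fast} to $(1-\Pi_{\le4K})u$, noting that $\Pi_K(1-\Pi_{\le4K})=0$.

With \eqref{E:ell2} this gives $\|G_1\|_{L^\infty L^2}\lesssim k\beta_k/K$. With \eqref{E:ell1} and $\beta_{k'}\le K$, it bounds each term of the first sum by $\beta_{k'}k'^{-1}\log k'$ in $L^\infty L^1$. Each term of the second sum has the same bound, by \eqref{E:ell3} and $\beta_{k'}=k'^{1/2}\ge K$. Thus $\|G_2\|_{L^\infty L^1}\lesssim\beta_kk^{-1}\log K$. Bernstein's inequality finishes the proof.
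\end{proof}

\section{Local smoothing estimates}
\label{S:smoothing}

Let $K>\Lambda$ and $h>0$. A radial function $e(t,x)\ge0$ on $\R\times\R^2$ is \emph{$(K,h)$-admissible} if $\int e\,dx\le1$ for all $t$ and
$$\partial_te+\dv j=s_1+s_2,\qquad |j|\le e,\qquad \|r_K^{1/2}s_1\|_{L^\infty L^1}\le h,\qquad \|s_2\|_{L^1L^1}\le h .$$
This class is convex and invariant under time translation. Put
$$\eps=\eps_K=(\beta_K/K)^{5/3}\le1 .$$
Let $\nu=\eta K$, where $\eta$ is a small absolute constant chosen in the next proof. To an admissible $e$ we associate
$$\tilde e=\Gamma_\nu*e,\qquad w=\Big(\frac{\la\nu x\ra}{\la\nu x/K^3\ra}\Big)^\kappa,\qquad \mu=w\Big(\frac1{r_\nu}+\eps\,r_\nu\tilde e\Big).$$
The weights $w$ and $\mu$ are slowly varying at frequency $K$, uniformly in $\eta\le1$. By Lemma \ref{L:radial}, $r_\nu\tilde e\lesssim\nu$. Hence
\begin{equation}
\label{E:mu}
1\le w\le K^{3\kappa},\qquad w(\eps\tilde e)^{1/2}\le\mu\lesssim Kw .
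\end{equation}

\begin{lemma}[Morawetz estimate]
\label{L:Mor}
Let $f\in C^1(\R;L^2)$ be radial, with spatial frequencies in $K/8\le|\xi|\le8K$, and let $e$ be $(K,h)$-admissible. Put $f^*=|f|+K^{-1}|\nabla f|$. On each unit time interval $J$,
\begin{align*}
K\int_J\!\int\mu|f|^2\le{}& CK^{3\kappa}\Big(1+\eps h+\frac{\eps h^2}K\Big)\|f\|_{L^\infty L^2}^2\\
&+C\int_J\!\int w\,|(i\partial_t+\Delta)f|\,f^*,
\end{align*}
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $\mathcal E(t,x)=\int_{|y|>|x|}\tilde e(t,y)\,dy\in[0,1]$, so that $\nabla\mathcal E=-2\pi x\tilde e$. We use the radial vector field
$$X=w\,\frac{x}{r_\nu}\,(2-\eps\mathcal E).$$
Write $\Phi=(i\partial_t+\Delta)f$. Since $f$ is radial, the momentum identity reads
\begin{align*}
\frac{d}{dt}\int X\cdot\operatorname{Im}(\bar f\nabla f)={}&2\int(\partial_r|X|)|\nabla f|^2-\frac12\int(\Delta\dv X)|f|^2\\
&+\int\partial_tX\cdot\operatorname{Im}(\bar f\nabla f)+\operatorname{Re}\int\bar\Phi\,(2X\cdot\nabla f+f\dv X).
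\end{align*}

The function $w|x|/r_\nu$ increases with $|x|$, and its radial derivative is $\gtrsim w/r_\nu$ for $\nu|x|\le K^3$. For larger $|x|$ we have $w/r_\nu\le K^{-2}w$. Differentiating $\mathcal E$ adds $2\pi\eps w|x|^2\tilde e/r_\nu$ to $\partial_r|X|$. This is comparable to $\eps wr_\nu\tilde e$ if $\nu|x|\ge1$, while $r_\nu\tilde e\lesssim r_\nu^{-1}$ if $\nu|x|\le1$. Using also $|\partial^\alpha\tilde e|\lesssim\nu^{|\alpha|}\tilde e$, we find
$$\partial_r|X|+K^{-2}w\gtrsim\mu,\qquad |\dv X|\lesssim\mu,\qquad |\Delta\dv X|\lesssim\eta^2K^2\mu .$$
Since $\mu$ is slowly varying, $\int\mu|\nabla f|^2\sim K^2\int\mu|f|^2$. None of these constants depends on $\eta$. So we can fix $\eta$ such that the first two terms of the identity are at least
$$cK^2\int\mu|f|^2-CK^{3\kappa}\|f\|_{L^2}^2 .$$

Next, convolve the equation for $e$ with $\Gamma_\nu$ and integrate over $|y|>|x|$. With $\sigma(t)=\|s_2(t)\|_{L^1}$, this gives
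$$|\partial_t\mathcal E|\lesssim|x|\tilde e+hr_\nu^{-1/2}+\sigma(t).$$
Hence, for any $\eta'>0$,
$$|\partial_tX|\lesssim(1+\eta'K)\mu+K^{3\kappa}\Big(\frac{\eps h^2}{\eta'K}+\eps\sigma(t)\Big).$$
The contribution of $(1+\eta'K)\mu$ is absorbed if $\eta'$ is small and $K$ is large. By \eqref{E:mu}, the term containing $\Phi$ is $O(K\int w|\Phi|f^*)$. The boundary terms are $O(K^{1+3\kappa}\|f\|_{L^\infty L^2}^2)$. Integrate over $J$ and divide by $K$.
\end{proof}

The wave equation supplies the admissible densities.

\begin{lemma}
\label{L:density}
Let $m(\xi)$ be $m_0(|\xi|)$ or $i\xi m_0(|\xi|)$, with $m_0$ real. Suppose that $m$ is supported in $|\xi|\lesssim K$ and $|\partial^\alpha m|\lesssim_\alpha\la\xi\ra^{-|\alpha|}$. Then $|m(D)U|^2\le C\delta\beta_K^2e$, where $C$ depends only on these bounds and $e$ is $(K,h)$-admissible with $h\lesssim K$. If
\begin{equation}
\label{E:rhohyp}
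\|P_k\rho\|_{L^2L^2}\lesssim\beta_k^{2/3}\qquad\text{for all }k\ge\Lambda^{4/3},
\end{equation}
then one can take $h\lesssim K\beta_K^{-1/3}$.
\end{lemma}

\begin{proof}
Let $e=|m(D)U|^2/(C\delta\beta_K^2)$, with $C$ chosen by \eqref{E:nbounds} so that $\int e\le1$. Outside $[0,T]$ it is constant in time. On $[0,T]$, for each component of $m$, the pair $(n',v')=m(D)U$ satisfies
$$\partial_t(n'^2+|v'|^2)+\dv(2n'v')=2(n',v')\cdot m(D)(n_{1L},-\nabla\rho).$$
Put the frequencies $k\le k_1$ of $\rho$ into $s_1$, and the rest of the source into $s_2$. By Lemma \ref{L:radial} and $\|\rho\|_{L^1}\le M^2$,
$$\|r_K^{1/2}s_1\|_{L^\infty L^1}\lesssim\frac{\min(K,k_1)^{3/2}}{\beta_K},\qquad
\|s_2\|_{L^1L^1}\lesssim1+\frac1{\beta_K}\sum_{k_1<k\lesssim K}k\|P_k\rho\|_{L^2L^2}.$$
Take $k_1=\infty$ for the first claim and $k_1=\Lambda^{4/3}$ for the second.
\end{proof}

Let $\tilde P_K=P_{\le4K}-P_{\le K/8}$ and $f_K=\tilde P_K\Pi_Ku$. Let $C_0$ be twice the constant of Lemma \ref{L:density} for $m(D)=P_{\le16K}$.

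\begin{lemma}[Local smoothing]
\label{L:smoothing}
Let $K>\Lambda$. Suppose that $e$ is $(K,h)$-admissible with $h\lesssim K$, and that $|n_{\le16K}|^2\le C_0\delta\beta_K^2e$. Put $Y_K=K^{2\kappa}(1+\eps h)^{1/2}$. Then
\begin{align}
\label{E:R1}
K^{1/2}\|\mu^{1/2}f_K\|_{L^2L^2}+\|f_K\|_{L^2L^\infty}+K\|\Pi_Ku-f_K\|_{L^2L^2}&\lesssim Y_K,
\end{align}
and
\begin{align}
\label{E:R2}
\|P_{\le k}\Pi_Ku\|_{L^2L^\infty}&\lesssim Y_K\log k &&(k\ge K),\\
\label{E:R3}
\|P_k\Pi_Ku\|_{L^2L^2}&\lesssim\frac{KY_K}{k^2}+\frac1k\min\Big(1,\frac{\beta_k}K\Big)\lesssim\frac{Y_K}k &&(k\ge8K).
\end{align}
\end{lemma}

\begin{proof}
We use the notation of Lemma \ref{L:G} and write $f=f_K=\tilde P_K\phi$. The quantities
$$\mathcal N=K^{1/2}\|\mu^{1/2}f\|_{L^2L^2},\qquad \mathcal Y=\|w^{1/2}\phi\|_{L^2L^\infty}$$
are finite. By Cauchy--Schwarz, $w(f^*)^2\lesssim\Gamma_K*(w|f|^2)$. Lemma \ref{L:radial} then gives
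\begin{equation}
\label{E:sup}
\|w^{1/2}f^*\|_{L^2L^\infty}\le C\mathcal N .
\end{equation}

Write $z=\phi-f=z_K+\sum_{8K\le k\le2L}z_k$, where $z_K=P_{\le K/8}\phi$ and $z_k=P_k\phi$ for $k\ge8K$. On the Fourier support of $z_k$, the symbol of $i\partial_t+\Delta$ has size $k^2$. Its inverse there is $k^{-2}$ times convolution with a Schwartz kernel, at scale $K^{-2}$ in $t$ and $k^{-1}$ in $x$. The two terms in \eqref{E:phi} therefore give $z_k=z_k'+z_k''$, with
\begin{equation}
\label{E:zk}
\begin{aligned}
\|w^{1/2}z_k'\|_{L^2L^2}&\lesssim\delta^{1/2}Kk^{-2}\mathcal Y,\\
\|z_k''\|_{L^\infty L^2}&\lesssim\frac{\beta_k}{kK}+\frac{K\log K}{k^2}.
\end{aligned}
\end{equation}
Here we used $\beta_k\lesssim K$ for $k\le2L$. Summing, with Bernstein's inequality,
$$K\|w^{1/2}z\|_{L^2L^2}+\|w^{1/2}z\|_{L^2L^\infty}\lesssim\delta^{1/2}\mathcal Y+K^{2\kappa}.$$
With \eqref{E:sup}, this shows that $\mathcal Y\le C\mathcal N+O(K^{2\kappa})$ if $\delta$ is small.

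The equation for $f$ is
$$(i\partial_t+\Delta)f=\tilde P_K(n_{\le16K}f)+\tilde P_K(Vz+G).$$
Since $n_{\le16K}$ has frequencies $\lesssim K$, we have $|n_{\le16K}|^2\lesssim\Gamma_\nu*|n_{\le16K}|^2\lesssim\delta\beta_K^2\tilde e$. By \eqref{E:mu} and $\beta_K\eps^{-1/2}\le K$,
$$w|n_{\le16K}|\lesssim\delta^{1/2}K\mu .$$
As the weights are slowly varying, the first forcing term contributes $O(\delta^{1/2}\mathcal N^2)$ in Lemma \ref{L:Mor}. For the second, Lemma \ref{L:G} with $k=8K$ gives
\begin{align*}
\|w^{1/2}\tilde P_K(Vz+G)\|_{L^2L^1}&\lesssim\delta^{1/2}K\|w^{1/2}z\|_{L^2L^2}+K^{2\kappa}\\
&\lesssim\delta\mathcal N+K^{2\kappa}.
\end{align*}
We pair this with \eqref{E:sup}. Lemma \ref{L:Mor} now yields
$$\mathcal N^2\le C\delta^{1/2}\mathcal N^2+O\big(K^{2\kappa}\mathcal N+K^{3\kappa}(1+\eps h)\big).$$
For small $\delta$ it follows that $\mathcal N+\mathcal Y\lesssim Y_K$.

Finally, \eqref{E:ell1} gives $\|P_k\Pi_Ku\|_{L^\infty L^2}\lesssim k^{-1}$ for $k\ge L$. Each of these pieces is $O(1)$ in $L^\infty L^\infty$. Together with \eqref{E:zk}, this proves \eqref{E:R1}--\eqref{E:R3}.
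\end{proof}

We apply Lemma \ref{L:smoothing} twice. The first application serves only to estimate $\rho$.

\begin{lemma}
\label{L:second}
The bound \eqref{E:rhohyp} holds, and $\|P_k\rho\|_{L^2L^2}\lesssim\beta_k$ for all $k$. For every $K>\Lambda$ and every $(K,h)$-admissible $e$ with $h\lesssim K\beta_K^{-1/3}$, the estimates \eqref{E:R1}--\eqref{E:R3} hold with
\begin{equation}
\label{E:Y}
Y_K=K^{2\kappa}(\beta_K^2/K)^{1/3}\le K^{2\kappa}\Lambda^{1/3}.
\end{equation}
\end{lemma}

\begin{proof}
Since $\eps K\le\beta_K$, Lemma \ref{L:smoothing} and the first part of Lemma \ref{L:density} give \eqref{E:R1}--\eqref{E:R3} with $Y_K=K^{2\kappa}\beta_K^{1/2}$.

For $k\lesssim\Lambda$, Bernstein's inequality gives $\|P_k\rho\|_{L^2}\lesssim k\lesssim\beta_k$. Let $k\gg\Lambda$. Since $P_k|P_{\le k/8}u|^2=0$, Lemma \ref{L:radial} and the mass bound give
$$\|P_k\rho\|_{L^2L^2}\lesssim k^{1/2}\|r_k^{-1/2}(1-P_{\le k/8})u\|_{L^2L^2}.$$
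Expand $u=\Pi_{\le\Lambda}u+\sum_{K>\Lambda}\Pi_Ku$. For $K\gtrsim k$ we have $r_k^{-1}\lesssim\mu$, and we estimate $f_K$ by \eqref{E:R1}. For all other pieces we use $r_k^{-1}\le k$. We then apply \eqref{E:R1} to $\Pi_Ku-f_K$ if $K\gtrsim k$, \eqref{E:R3} if $K\ll k$, and \eqref{E:ell1} to $\Pi_{\le\Lambda}u$. The result is
$$\|P_k\rho\|_{L^2L^2}\lesssim\frac{\beta_k^2}k+\sum_{K>\Lambda}K^{2\kappa}\beta_K^{1/2}\min\Big(1,\frac kK\Big)^{1/2}\lesssim\frac{\beta_k^2}k+k^{3\kappa}\beta_k^{1/2}.$$
Since $k\le\beta_k^2$, both bounds on $\rho$ follow.

The second part of Lemma \ref{L:density} is now available. Average the given $e$ with the density it provides for $P_{\le16K}U$, and apply Lemma \ref{L:smoothing} again. This gives \eqref{E:Y}, because $\eps K\beta_K^{-1/3}=(\beta_K^2/K)^{2/3}\ge1$.
\end{proof}

\section{2-d Zakharov system}
\label{S:Zak}

We now prove \eqref{E:outline} and deduce the theorems. The increments of $E_\Lambda$ are integrals of $u\bar u$ against potentials of the following kind. Put
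$$\gamma_k=\min(k,\omega)\beta_k=\frac{\omega k}{\beta_k},\qquad \|W\|_*=\sum_{l\in\mathbb Z}\|W\|_{L^2([l,l+1]\times\R^2)} .$$
A radial function $W$ is a \emph{test potential of duration $\tau$} if it vanishes outside a time interval of length $\tau$ and has three properties.
\begin{itemize}
\item[(W1)] For all $k$, $\|P_{\le k}W\|_{L^\infty L^2}\lesssim\gamma_k$.
\item[(W2)] For $k\ge K\ge\Lambda$, $\|(1-\Pi_{\le K})P_{\le k}W\|_*\lesssim\gamma_kkK^{-2}$.
\item[(W3)] For $k\sim K>\Lambda$, we have $|P_{\le k}W|^2\lesssim\gamma_K^2e$ for some $(K,h)$-admissible $e$ with $h\lesssim K\beta_K^{-1/3}$.
\end{itemize}
We write $g^\flat=\Pi_{\le16\Lambda}g$.

\begin{lemma}[Trilinear estimates]
\label{L:tri}
Let $W$ be a test potential of duration $\tau$, and let $u_1,u_2$ be any time translates of $u$.
\begin{enumerate}
\item \label{I:high} We have
$$\Big|\iint W\big(u_1\overline{u_2}-u_1^\flat\overline{u_2^\flat}\big)\,dx\,dt\Big|\lesssim\omega\la\tau\ra(\tau^{1/4}+\Lambda^{-1/10}).$$
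\item \label{I:low} If $W$ has spatial frequencies in $|\xi|\ge\omega$, then
$$\Big|\iint Wu_1^\flat\overline{u_2^\flat}\,dx\,dt\Big|\lesssim\omega\tau .$$
\end{enumerate}
\end{lemma}

The proof is a case analysis based on Lemmas \ref{L:elliptic} and \ref{L:second}, and is given in the appendix.

\begin{lemma}
\label{L:test}
The functions $I^2\partial_tn$ and $P_{\le\omega}\partial_tn$ are test potentials of duration $T$. Uniformly in $s\in\R$,
$$W^s(t)=\omega(1-P_{\le\omega})\big(n(t+s)-n(t)\big)$$
is a test potential of duration $T+|s|$.
\end{lemma}

\begin{proof}
In all cases (W1) follows from \eqref{E:nbounds}. For (W2), write $1-\Pi_{\le K}=\vartheta_K*\partial_t$, where $|\vartheta_K(t)|\lesssim\la K^2t\ra^{-10}$.

Let $W=m_1(D)\partial_tn$ with $m_1(D)=I^2$ or $P_{\le\omega}$. Then $\partial_tP_{\le k}W$ is the sum of $\mathbf 1_{[0,T]}m_1(D)\Delta P_{\le k}(n+\rho)$ and point masses at $t=0$ and $t=T$. The first part is $O(k\gamma_k)$ in $L^2L^2$, by \eqref{E:nbounds} and Lemma \ref{L:second}. It contributes $k\gamma_kK^{-2}$. The point masses have size $O(\gamma_k)$ in $L^2_x$ and contribute $\gamma_kK^{-1}\le k\gamma_kK^{-2}$. This proves (W2). By \eqref{E:first},
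$$|P_{\le k}W|^2\lesssim\min(K,\omega)^2|m(D)U|^2+n_{1L}^2,\qquad m(\xi)=\frac{i\xi\,m_1(\xi)\chi(|\xi|/k)}{\min(K,\omega)}.$$
Lemma \ref{L:density} applies to $m$, and the static density $n_{1L}^2/\Lambda$ is admissible. This proves (W3).

For $W^s$, note that $P_{\le k}W^s=0$ unless $k\gtrsim\omega$, in which case $\gamma_k\sim\omega\beta_k$. Property (W2) then follows from \eqref{E:nbounds}. Property (W3) follows from Lemma \ref{L:density} with $m(D)=(1-P_{\le\omega})P_{\le k}$, after averaging the density with its time translate.
\end{proof}

Let $H(t)=-\Delta+n(t)$. Multiplication by a real $n\in H^{-1/2}(\R^2)$ is infinitesimally form bounded with respect to $-\Delta$. So $H$ is self-adjoint with form domain $H^1$, and it depends continuously on $n\in H^{-1/2}$ in the norm resolvent sense. Define
$$F(E)=E\,\chi\Big(\frac{E}{2^{10}\omega}\Big)^2,\qquad E_\Lambda(t)=\big\la F(H(t))u(t),u(t)\big\ra+\tfrac12\|IU(t)\|_{L^2}^2 .$$
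For fixed $\Lambda$, the quantity $E_\Lambda$ is a continuous function of $(u,U)\in L^2\times H^{-1/2}$.

\begin{lemma}[Increment estimate]
\label{L:incr}
Under \eqref{E:standing},
$$|E_\Lambda(T)-E_\Lambda(0)|\le C(M)\,\omega\,(T^{1/4}+\Lambda^{-1/10}).$$
\end{lemma}

\begin{proof}
We write $\approx$ for equality up to an error of the stated size. We have $F(E)=\int q(s)e^{-isE}\,ds$ with $|q(s)|\lesssim\omega^2\la\omega s\ra^{-10}$. For fixed $s$,
$$\frac d{dt}\int u(t+s)\overline{u(t)}\,dx=-i\int\big(n(t+s)-n(t)\big)u(t+s)\overline{u(t)}\,dx .$$
For large positive $t$, the integral on the left equals $\la e^{-isH(T)}u(T),u(T)\ra$. For large negative $t$, it equals $\la e^{-isH(0)}u_0,u_0\ra$. Hence the increment of the first term of $E_\Lambda$ is
$$D_1=-i\int q(s)\iint\big(n(t+s)-n(t)\big)u(t+s)\overline{u(t)}\,dx\,dt\,ds .$$
The contribution of $(1-P_{\le\omega})n$ is $\approx0$, by both parts of Lemma \ref{L:tri} applied to $W^s$. With $W=P_{\le\omega}\partial_tn$, the rest equals
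$$-i\int q(s)\int_0^s\iint W(t)\,u(t+s-s')\overline{u(t-s')}\,dx\,dt\,ds'\,ds .$$
Since $\int|sq(s)|\,ds\lesssim1$, Lemma \ref{L:tri}\eqref{I:high} lets us replace $u$ by $u^\flat$. On a pair of exponentials $e^{-iEt}$, $e^{-iE't}$, the integrations in $s$ and $s'$ act as multiplication by
$$-i\int q(s)e^{-iEs}\int_0^se^{i(E-E')s'}\,ds'\,ds=\frac{F(E)-F(E')}{E-E'} .$$
This equals $1$ for $|E|,|E'|\le2^{10}\omega$, and the temporal frequencies of $u^\flat$ are at most $2^9\omega$ in modulus. Therefore
$$D_1\approx\iint(P_{\le\omega}\partial_tn)|u^\flat|^2 .$$

By \eqref{E:first}, the increment of the second term of $E_\Lambda$ is
$$D_2=\int_0^T\!\!\int n_{1L}(n+\rho)-\iint(I^2\partial_tn)\rho\approx-\iint(I^2\partial_tn)|u^\flat|^2 .$$
Here the first integral is $O(\Lambda^{3/2})$, and we used Lemma \ref{L:tri}\eqref{I:high} on the second. The symbol of $P_{\le\omega}-I^2$ vanishes for $|\xi|\le\omega$. So $D_1+D_2\approx0$ by Lemma \ref{L:tri}\eqref{I:low}.
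\end{proof}

\begin{proof}[Proof of Theorem \ref{T:conc}]
Let $M=\|u_0\|_{L^2}+1$ and fix $0<\theta<\frac16$. Move the initial time toward the blow-up time, so that $T^*\le1$ and $C(M)(T^*)^{1/4}\le\theta\delta/2$. This choice does not involve the size of $n$. Define $n_{1L}$ and $U$ from the new initial data, and let $\Lambda\to\infty$.

The symbol of $\omega^{-1}I^2$ is $O(\la\xi\ra^{-1})$ and tends to zero pointwise. So $\|IU(t)\|_{L^2}^2=o(\omega)$, uniformly on compact subsets of $[0,T^*)$. Likewise $F/\omega$ is uniformly bounded and tends to zero pointwise. By the spectral theorem for $H(0)$, it follows that $E_\Lambda(0)=o(\omega)$.

On the other hand, $\|IU(t)\|_{L^2}\gtrsim\|U(t)\|_{H^{-1/2}}\to\infty$ as $t\uparrow T^*$. So for large $\Lambda$ there is a first time $T_\Lambda$ at which
$$b^2:=\|IU(T_\Lambda)\|_{L^2}^2=\tfrac12\delta\omega,$$
and $T_\Lambda\to T^*$. Put $R=R(T_\Lambda)$. Since $\|n(T_\Lambda)\|_{\mathcal W}\lesssim\Lambda$, we have $\Lambda R\to\infty$.

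For fixed $\Lambda$, approximate the data in $\mathbf H$ by radial $H^\infty$ data. The corresponding solutions converge in $C([0,T_\Lambda];\mathbf H)$ and eventually satisfy \eqref{E:standing}. Passing to the limit in Lemma \ref{L:incr}, we obtain for large $\Lambda$
\begin{equation}
\label{E:small}
E_\Lambda(T_\Lambda)\le\theta\delta\omega=2\theta b^2 .
\end{equation}

All functions are now evaluated at time $T_\Lambda$. We have $\|n_{\le\omega/2}\|_{L^2}\le b$ and $\|n-n_{\le\omega/2}\|_{H^{-3/4}}\lesssim\omega^{-1/4}$. Since $H^1\cdot H^1\subset H^{3/4}$,
\begin{equation}
\label{E:form}
\Big|\int n|g|^2\Big|\le b\|g\|_{L^4}^2+C\omega^{-1/4}\|g\|_{H^1}^2\qquad(g\in H^1).
\end{equation}
Let $\psi=\chi(H/2^{10}\omega)u$. This function is radial, $\|\psi\|_{L^2}\le M$, and
$$\la F(H)u,u\ra=\|\nabla\psi\|_{L^2}^2+\int n|\psi|^2.$$
By \eqref{E:small} and \eqref{E:form},
$$\|\nabla\psi\|_{L^2}^2+(\tfrac12-2\theta)b^2\le b\|\psi\|_{L^4}^2+C\omega^{-1/4}\|\psi\|_{H^1}^2 .$$
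With \eqref{E:GN}, this first gives $\|\nabla\psi\|_{L^2}\lesssim\Lambda$. Young's inequality then gives
\begin{equation}
\label{E:neg}
\|\nabla\psi\|_{L^2}^2+\theta b^2\le\frac{\|\psi\|_{L^4}^4}{2(1-6\theta)}+o(\omega).
\end{equation}

Let $\zeta(x)=\chi(2|x|/R)$. The radial bound $|x||\psi(x)|^2\lesssim\|\psi\|_{L^2}\|\nabla\psi\|_{L^2}$ shows that $\|\psi\|_{L^4}^4\le\|\zeta\psi\|_{L^4}^4+O(\Lambda/R)$. Also $\|\nabla(\zeta\psi)\|_{L^2}\le\|\nabla\psi\|_{L^2}+O(1/R)$. Since $\Lambda R\to\infty$, \eqref{E:GN} yields
$$\|\psi\|_{L^4}^4\le2\|Q\|_{L^2}^{-2}\|\zeta\psi\|_{L^2}^2\|\nabla\psi\|_{L^2}^2+o(\omega).$$
Insert this in \eqref{E:neg}. Because $\theta b^2$ is a fixed positive multiple of $\omega$, we conclude that for large $\Lambda$
\begin{equation}
\label{E:concpsi}
\|\zeta\psi\|_{L^2}^2\ge(1-6\theta)\|Q\|_{L^2}^2 .
\end{equation}

It remains to pass from $\psi$ to $u$. By \eqref{E:form} and \eqref{E:GN}, there is a constant $C_1$, independent of $\Lambda$, with $H+C_1\omega\ge-\frac12\Delta+\omega$. Thus $B=\omega(H+C_1\omega)^{-1}$ satisfies $0\le B\le1$ and $\|\nabla B\|_{L^2\to L^2}\lesssim\Lambda$. We have
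$$[\zeta,B]=\omega^{-1}B[H,\zeta]B,\qquad [H,\zeta]g=-\dv(g\nabla\zeta)-\nabla\zeta\cdot\nabla g .$$
Hence $\|[\zeta,B]\|\lesssim(\Lambda R)^{-1}\to0$. The operator $\chi(H/2^{10}\omega)$ is a continuous function of $B$, and that function does not depend on $\Lambda$. Approximating it uniformly by polynomials on $[0,1]$, we see that $\|[\zeta,\chi(H/2^{10}\omega)]\|\to0$. Therefore $\|\zeta\psi\|_{L^2}\le\|\zeta u\|_{L^2}+o(1)$.

By \eqref{E:concpsi}, the upper limit in the theorem is at least $(1-6\theta)\|Q\|_{L^2}^2$. Let $\theta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:global}]
If $T^*<\infty$, then Theorem \ref{T:conc} with $R(t)=1$ and mass conservation give $\|u_0\|_{L^2}\ge\|Q\|_{L^2}$, contrary to the hypothesis. Negative times are covered by the symmetry $(u,n)(t)\mapsto(\bar u,n)(-t)$. Lipschitz dependence follows by iterating the local theory finitely many times.
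\end{proof}

\appendix
\section{Proof of the trilinear estimates}

Throughout the appendix, $Y_K$ is given by \eqref{E:Y}.

\begin{proof}[Proof of Lemma \ref{L:tri}\eqref{I:high}]
We telescope in temporal frequency:
$$u_1\overline{u_2}-u_1^\flat\overline{u_2^\flat}=\sum_{K\ge32\Lambda}\big(\Pi_Ku_1\overline{\Pi_{\le K}u_2}+\Pi_{\le K/2}u_1\overline{\Pi_Ku_2}\big).$$
By symmetry it suffices to sum $|\iint Wa\bar b|$ over the following pairs. The first factor is $a=\Pi_Ku_1$ with $K\ge32\Lambda$. The second is either \emph{high}, $b=\Pi_{K'}u_2$ with $\Lambda<K'\le K$, or \emph{low}, $b=\Pi_{\le\Lambda}u_2$. Next we telescope in spatial frequency:
$$a\bar b=P_{\le4K}a\,\overline{P_{\le4K}b}+\sum_{k\ge8K}\big(P_ka\,\overline{P_{\le k}b}+P_{\le k/2}a\,\overline{P_kb}\big).$$
Set $k=4K$ for the first term. In every term, $W$ may be replaced by $P_{\le4k}W$.

If $b$ is low or $K'\le K/8$, then $a\bar b$ has temporal frequencies of modulus at least $K^2/8$. In that case $W$ may be replaced by $W'=(1-\Pi_{\le K/8})P_{\le4k}W$. By (W1) and (W2),
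\begin{equation}
\label{E:Wprime}
\|W'\|_*\lesssim\la\tau\ra\gamma_k\min(1,\tau^{1/2},kK^{-2}).
\end{equation}

Call a term \emph{acceptable} if it is $O(\la\tau\ra\omega\beta_k^{-1/6}k^{5\kappa})$. For each $k$ there are $O(\log^2k)$ terms, and
$$\sum_{k\ge\Lambda}\beta_k^{-1/6}k^{5\kappa}\log^2k\lesssim\Lambda^{-1/10}.$$
So the acceptable terms have the required sum. Since $\gamma_k/k=\omega/\beta_k$, any term bounded by
\begin{equation}
\label{E:acc}
\la\tau\ra\,\frac{\gamma_k}k\,\Lambda^{2/3}k^{5\kappa}
\end{equation}
is acceptable.

\medskip
\noindent\underline{Case 1. $k=4K$, $b$ high, $K'>K/8$.} The factors are translates of $f_K$ and $f_{K'}$, plus errors of size $O(Y_K/K)$ in $L^2L^2$. In a term containing an error, put the other factor in $L^2L^\infty$ by \eqref{E:R1} or \eqref{E:R2}, and use (W1). This gives \eqref{E:acc}.

For the remaining term, use Cauchy--Schwarz. It suffices to bound $\iint|P_{\le4k}W||f_K|^2$ for time translates of $W$, and likewise with $K'$. By (W3), frequency localization and \eqref{E:mu},
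$$|P_{\le4k}W|\lesssim\gamma_K\tilde e^{1/2}\le\gamma_K\eps^{-1/2}\mu .$$
Lemma \ref{L:second} therefore gives the bound
$$\la\tau\ra\frac{\gamma_K}K\eps^{-1/2}Y_K^2=\la\tau\ra\,\omega K^{4\kappa}K^{1/6}\beta_K^{-1/2}.$$
This is acceptable because $K\le\beta_K^2$.

\medskip
\noindent\underline{Case 2. $k=4K$, and $b$ low or $K'\le K/8$.} Use \eqref{E:Wprime}, then \eqref{E:R2} for $a$ and the mass bound for $b$. The result is $\la\tau\ra\gamma_KK^{-1}Y_K\log K$, which is within \eqref{E:acc}.

\medskip
\noindent\underline{Case 3. $k\ge8K$, $b$ high.} Use (W1), then \eqref{E:R3} for the factor at frequency $k$ and \eqref{E:R2} for the other. This gives \eqref{E:acc}.

\medskip
\noindent\underline{Case 4. $k\ge8K$, $b$ low, the term $P_{\le k/2}a\,\overline{P_kb}$.} By \eqref{E:Wprime}, \eqref{E:R2} and \eqref{E:ell1}, we get the bound
$$\la\tau\ra\gamma_k\min\Big(1,\frac k\omega\Big)\frac{\beta_k^2}{k^2}\,Y_K\log k=\la\tau\ra\frac{\gamma_k}kY_K\log k ,$$
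which is within \eqref{E:acc}.

\medskip
\noindent\underline{Case 5. $k\ge8K$, $b$ low, the term $P_ka\,\overline{P_{\le k}b}$.} Use \eqref{E:Wprime}, the first inequality in \eqref{E:R3}, and \eqref{E:ell2}. The part $KY_Kk^{-2}$ of \eqref{E:R3} contributes
$$\la\tau\ra\frac{\gamma_k}k\,Y_K\frac{\Lambda+\log k}K,$$
which is within \eqref{E:acc}. The other part contributes at most
$$\la\tau\ra\,\omega\,\tau^{1/4}\min\Big(1,\frac{k^{1/2}}K\Big)\frac{\Lambda+\log k}{\max(K,\beta_k)} .$$
The sum over $k$ is dominated by $k\sim K^2$ and is $O(\la\tau\ra\omega\tau^{1/4}(\Lambda+\log K)/K)$. Summing over $K\ge32\Lambda$ gives $O(\la\tau\ra\omega\tau^{1/4})$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:tri}\eqref{I:low}]
Telescope $u_1^\flat\overline{u_2^\flat}$ in spatial frequency as above. Only terms whose larger frequency satisfies $k\gtrsim\omega$ contribute. For these, \eqref{E:ell1} gives $\|P_ku_i^\flat\|_{L^\infty L^2}\lesssim k^{-1}$. By (W1) and \eqref{E:ell2}, the integral is bounded by a constant times
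$$\tau\sum_{k\gtrsim\omega}\frac{\gamma_k}k(\Lambda+\log k)\lesssim\tau\omega\sum_{k\gtrsim\omega}\frac{\Lambda+\log k}{k^{1/2}}\lesssim\tau\omega .\qedhere$$
\end{proof}

\end{document}
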